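# Which pure type systems normalize? A decidable criterion, and termination of the λΠ-calculus modulo

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which functional pure type systems normalize. Such a system is strongly normalizing exactly when one explicit pattern is absent from a signed graph read off from its axioms and rules. When the pattern is present, some term has no normal form. Normalization of a finite functional pure type system is therefore decidable, in polynomial time. The same pattern governs termination of the Cousineau–Dowek embedding into the λΠ-calculus modulo. The embedding preserves termination whenever every sort contains a type, and it can fail to do so otherwise.

## 1. Introduction

A pure type system $P=(S,\mathcal A,\mathcal R)$ consists of sorts, axioms $s:s'$, and rules $(a,b,c)$. The rule $(a,b,c)$ gives $\Pi x{:}A.B$ the sort $c$ when $A:a$ and $B:b$. The system is *functional* if $s$ determines $s'$ and $(a,b)$ determines $c$. It is *weakly* or *strongly normalizing* if every typable term, in every context, is so for β-reduction, including reduction inside annotations.

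### 1.1 The criterion

Let $G$ be the directed graph on $S$ in which each rule $(a,b,c)$ contributes a *negative* edge $a\to c$ and a *positive* edge $b\to c$. Edges remember their rules. A walk, possibly empty, is *even* or *odd* according to its number of negative edges, and *positive* if it has none. *Component* means strongly connected component.

For $X\subseteq S$, let $K(X)$ be the set of sorts reachable by a positive walk from some $t'$ such that $t:t'$ and $t\in X$. These are the possible sorts of types $A_1\to\dots\to A_n\to t$ with $t\in X$.

Let $C$ be a component of $G$. The graph $G_C$ has vertex set $K(C)$. Its edges are the edges of $G$ between these vertices that come from rules $(a,b,c)$ with $b\in K(C)$. A *quantifier sort* of $C$ is a sort $a\in K(C)$ for which there is a rule $(a,b,c)$ with $b,c\in C$.

**Definition.** An *obstruction* consists of a component $C$ of $G$ and a component $D$ of $G_C$ such that:

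- **(O1)** $C$ contains an odd closed walk, and it contains all three sorts of some rule.
- **(O2)** $D$ contains a negative edge of $G_C$, and there is a rule $(a,b,c)$ with $a\in K(D)$ and $b,c\in D$.
- **(O3)** From some (hence every) sort of $D$, the graph $G_C$ has both an even and an odd walk to the set of quantifier sorts of $C$.

Informally, $C$ is a logic with negation and implication, $D$ is an impredicative universe closed under power types, and the logic can quantify over those power types.

The *live* sorts form the least set that contains both sorts of every axiom and contains $c$ whenever it contains $a$ and $b$ for a rule $(a,b,c)$. They are the sorts that contain a type in some context. The *live part* of $P$ is its restriction to these sorts.

**Theorem A.** *For a functional pure type system $P$, the following are equivalent:*

1. *$P$ is strongly normalizing.*
2. *$P$ is weakly normalizing.*
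3. *The live part of $P$ has no obstruction.*

Condition 3 involves only reachability computations, with parity tracked in a double cover of the graph. This gives:

**Corollary.** *Whether a finite functional pure type system normalizes is decidable in polynomial time.*

Let $\lambda\Pi_P$ be the instance of the λΠ-calculus modulo into which Cousineau and Dowek [5] embed $P$. Its definition is recalled in Section 7. Reduction in it includes both β and the rewrite rules.

**Theorem B.** *For functional $P$, the calculus $\lambda\Pi_P$ is strongly normalizing if and only if it is weakly normalizing, if and only if $P$ has no obstruction. In particular, if every sort is live, then $\lambda\Pi_P$ terminates exactly when $P$ does. There is a strongly normalizing $P$ with three sorts, one of them not live, for which $\lambda\Pi_P$ is not weakly normalizing.*

**Examples.**

- The system with $*:*$ and the rule $(*,*,*)$ has the obstruction $C=D=\{*\}$.
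- Systems $U$ and $U^-$ have the obstruction $C=\{*\}$, $D=\{\Box\}$.
- In the Calculus of Constructions the only possible $D$ is $\{\Box\}$. Since $K(D)$ is empty, (O2) fails.
- In the rank system of [16], which has a circular axiom, negative edges increase the rank. So (O1) fails.

### 1.2 Previous work and what is new

Strong normalization is known for many individual systems [8, 9, 12], and its failure is known for systems containing $U^-$ [4, 9, 11]. Melliès and Werner [13] prove it for systems that have a suitable realizability model, which must be supplied separately. Roux and van Doorn [15] give operations on systems that preserve weak normalization.

The strongest general result is OpenAI's recent proof [14] of the Barendregt–Geuvers–Klop conjecture, following the partial result of [3]: every weakly normalizing pure type system, functional or not, is strongly normalizing. That theorem takes weak normalization as its hypothesis, and its model is built from the normal forms the hypothesis provides. It does not tell us which systems normalize.

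Cousineau and Dowek proved that termination of $\lambda\Pi_P$ implies termination of $P$, and they assumed termination of $\lambda\Pi_P$ in their conservativity theorem. Dowek [6] proved termination of β-reduction for the encodings of simple type theory and the Calculus of Constructions. Assaf [1] proved conservativity without termination, leaving preservation of termination open. Felicissimo [7] avoided the question by changing the encoding.

The new results here are the implication 3 ⇒ 1 of Theorem A, which has no normalization hypothesis, the resulting classification and decision procedure, and Theorem B. Non-functional systems are not treated.

The proof uses Tait–Girard candidates and shares its architecture with [14], to which the following ideas are credited:

- processing the components of a signed graph in order;
- treating sign-consistent and unary components separately;
- tables indexed by stacks, built by well-founded recursion or in finite stages with a uniform bound;
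- deriving a paradox from a forbidden configuration.

In particular, [14] already derives a graph exclusion from weak normalization, and I claim no priority for a statement of the form 2 ⇒ 3. It is proved here for our exact criterion. No result of [14] is assumed.

The additional difficulty is a circularity. Interpreting types requires their normal forms, but types may be computed by the very terms whose normalization is being proved. We break this circle with *good* terms, whose well-founded rank also controls their types and the instances needed to type their applications. The device is in the spirit of typed operational semantics [10]. Reducibility and invariance under conversion are then proved together, by induction on this rank.

## 2. Preliminaries

We use the standard metatheory [2]: confluence, generation, weakening, substitution, subject reduction, correctness of types, and uniqueness of types up to conversion. None of these requires normalization.

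*Term* means typable term in a context. A *type* is a term whose type is a sort, called its *sort*. The *level* $\operatorname{lev}M$ is the sort of the type of $M$. It is undefined when that type is a sort with no axiom, and then "$\operatorname{lev}M\in X$" is false. Sorts and levels are invariant under conversion and well-typed substitution.

For an application $FN$, the triple $(\operatorname{lev}N,\operatorname{lev}FN,\operatorname{lev}F)$ is a rule. Hence a positive walk leads from the level of $HN_1\cdots N_k$ to that of $H$. A term is *neutral* if it has the form $xN_1\cdots N_k$ with $k\ge0$. In particular:

> **(H)** The head variable of a neutral type of sort $t$ has its level in $K(\{t\})$.

Theorem A follows from two propositions.

**Proposition 1.** *A finite functional system without an obstruction is strongly normalizing.*

**Proposition 2.** *Suppose a finite functional system has an obstruction. After adding constants $O_s:s$ and $\bot_s:s$ for each sort $s$, it has a term with no normal form.*

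*Proof of Theorem A.* An obstruction of a subsystem gives an obstruction of the whole system: take the components containing $C$ and $D$. Conversely, every obstruction is witnessed by finitely many axioms and rules.

By induction on derivations, only live sorts occur in derivable judgments. So each derivation belongs to a finite subsystem of the live part, and Proposition 1 gives 3 ⇒ 1. The implication 1 ⇒ 2 is immediate.

For 2 ⇒ 3, note that every live sort contains a normal type in a suitable context. An axiom $s:s'$ supplies the type $s$ of sort $s'$ and a type variable of sort $s$, and rules supply arrow types. If the live part has an obstruction, replace the constants in the term of Proposition 2 by such types. This creates no redex, and the reductions of the resulting term correspond exactly to those of the original. So it has no normal form. ∎

Sections 3–5 prove Proposition 1. In them, $P$ is finite and functional and has no obstruction.

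## 3. Good terms

Write $\operatorname{nf}M$ for the normal form of $M$, and $\operatorname{ty}M$ for the normal form of its type, when these exist. The *successors* of $M$ are:

- its immediate subterms, with the context extended under binders;
- its one-step reducts;
- $\operatorname{ty}M$, unless this is a sort;
- $B[N/x]$, if $M=FN$ and $\operatorname{ty}F=\Pi x{:}A.B$.

Inductively, $M$ is *good* if $\operatorname{ty}M$ exists and all successors of $M$ are good. Its *rank* is the height of its finite tree of successors. Good terms are strongly normalizing. By uniqueness of types, goodness and rank are unaffected by renaming, weakening, or converting declarations in the context.

An application $FN$ is *ready* if $F$, $N$ and $B[N/x]$ are good, where $\operatorname{ty}F=\Pi x{:}A.B$. Readiness is preserved by reducing $F$ or $N$. A ready application has the good normal type $\operatorname{nf}(B[N/x])$. It is therefore good as soon as its one-step reducts are good.

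**Lemma 3.**

1. *Typable sorts are good. A product or abstraction with good immediate subterms is good.*
2. *A ready neutral application is good.*
3. *If $(\lambda x{:}A.M)N$ is ready and $M[N/x]N_1\cdots N_k$ is good, then $(\lambda x{:}A.M)NN_1\cdots N_k$ is good.*

*Proof.* (1) Sorts have no successors. For products, induct on the sum of the ranks of the two subterms. The same induction works for $\lambda x{:}A.M$, because its normal type $\Pi x{:}\operatorname{nf}A.\operatorname{ty}M$ is good by the product case.

(2) Induct on the sum of the ranks of the function and the argument. Every reduct is again ready and neutral.

(3) Induct on $k$, and then on the sum of the ranks of $\lambda x{:}A.M,N,N_1,\dots,N_k$. First, the term is ready. For $k=0$ this is assumed. For $k>0$, its function part is good by induction and has the same normal type as $M[N/x]N_1\cdots N_{k-1}$. The required instance is thus a successor of the given good term.

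Each reduct is either that good term or arises by reducing one of the listed components. In the latter case the hypotheses persist, and the inner induction applies. ∎

Call a sort $s$ *settled* if every ready application $FN$ with $\operatorname{lev}F=s$ is good. We will show that all sorts are settled.

Fix a countable context $\Delta$ in which every type over $\Delta$ is the declared type of infinitely many variables. It is built by dovetailing, and judgments over it use finite initial segments. Every finite context can be renamed into $\Delta$.

Let $\mathsf G$ be the set of good $\Delta$-terms. A *candidate* is a set $X\subseteq\mathsf G$ such that:

- $X$ contains every good neutral term;
- if $(\lambda x{:}A.M)N$ is ready and $M[N/x]\vec N\in X$, then $(\lambda x{:}A.M)N\vec N\in X$.

Let $\mathrm{Cand}$ be the set of candidates. By Lemma 3, $\mathsf G$ is the greatest candidate. Intersections of candidates are candidates, so there is also a least one.

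## 4. Settling a component

Let $C$ be a component of $G$, or the empty set. Let $L$ be a set of settled sorts, disjoint from $C$, such that both $L$ and $L\cup C$ are closed under predecessors in $G$.

An *interpretation of $C$* has two ingredients. The first is a nonempty set $\operatorname{Val}(T)$ for each $\Delta$-type $T$, depending only on its conversion class. An *environment* $\eta=(\sigma,\rho)$ for a context $\Gamma$ then consists of a well-typed substitution $\sigma$ from $\Gamma$ to $\Delta$, and values $\rho(x)\in\operatorname{Val}(A\sigma)$ for $x{:}A\in\Gamma$.

The second ingredient is a candidate $[\![T]\!]\eta$ for each normal type or sort $T$ over $\Gamma$, unaffected by weakening or converting declarations. It must satisfy conditions (I1)–(I3).

**(I1)** $[\![T]\!]\eta=\mathsf G$ if $T$ is a sort or the sort of $T$ is outside $C$.

**(I2)** If $\Pi x{:}A.B$ has its sort in $C$, then $[\![\Pi x{:}A.B]\!]\eta$ is the set of $F\in\mathsf G$ such that
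$$FN\in[\![B]\!]\,\eta[x\mapsto(N,d)]$$
whenever $N:A\sigma$, $\;N\in[\![A]\!]\eta$, $\;d\in\operatorname{Val}(A\sigma)$, and $FN$ is ready.

The set in (I2) is always a candidate. For neutral terms use Lemma 3(2). For expansions, note that replacing $F$ by a good reduct preserves readiness of $FN$.

An environment is *valid* if, for every good variable $x$ of $\Gamma$:

- $\sigma(x)\in[\![\operatorname{ty}x]\!]\eta$;
- $\sigma(x)$ is a variable unless $\operatorname{lev}x\in L\cup C$.

A good term $M$ is *sound* if $M\sigma\in[\![\operatorname{ty}M]\!]\eta$ for every valid $\eta$.

**(I3)** Suppose all good terms of rank less than $n$ are sound. Let $\Pi x{:}A.B$ be normal, with its sort and the sort of $B$ in $C$. Let $N:A$, with $N$ and $B[N/x]$ good of rank less than $n$. Then for every valid $\eta$ there is $d\in\operatorname{Val}(A\sigma)$ such that
$$[\![B]\!]\,\eta[x\mapsto(N\sigma,d)]\ \subseteq\ [\![\operatorname{nf}(B[N/x])]\!]\eta .$$

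**Lemma 4.** *If $C$ has an interpretation, then every good term is sound and every sort in $C$ is settled.*

*Proof.* Induct on the rank of $M$, and let $\eta$ be valid. Variables and sorts are immediate.

Suppose $M$ is a product or abstraction with domain $A$. By induction $A\sigma$ is good. A fresh variable of type $A\sigma$ is then good and neutral, so mapping the bound variable to it, with any value, gives a valid environment. The instantiated body is good by induction, and $M\sigma$ is good by Lemma 3(1).

This suffices unless $M=\lambda x{:}A.M_0$ has its level in $C$. In that case take $N,d$ as in (I2). The environment $\eta'=\eta[x\mapsto(N,d)]$ is valid, since $\operatorname{lev}x\in L\cup C$. By induction the contractum of $(M\sigma)N$ lies in $[\![\operatorname{ty}M_0]\!]\eta'$. Hence so does the ready redex $(M\sigma)N$.

Now let $M=FN$, with $\operatorname{ty}F=\Pi x{:}A.B$. The terms $F$, $N$ and $B[N/x]$ have smaller rank, so their $\sigma$-instances are good. Write $\operatorname{ty}(F\sigma)=\Pi x{:}A'.B'$. Then $B'[N\sigma/x]$ is a reduct of $(B[N/x])\sigma$. Thus $M\sigma$ is ready. There are three cases.

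- **$\operatorname{lev}F\in L$.** Then $M\sigma$ is good because that level is settled. Nothing more is required, since $\operatorname{lev}M\in L$.
- **$\operatorname{lev}F\in C$.** By induction and (I2), $M\sigma\in[\![B]\!]\eta[x\mapsto(N\sigma,d)]$ for every $d$. Conclude by (I3) if the sort of $B$ is in $C$, and by (I1) otherwise.
- **$\operatorname{lev}F\notin L\cup C$.** Write $M=HN_1\cdots N_k$, with $H$ a variable or an abstraction. Then $\operatorname{lev}H\notin L\cup C$. If $H$ is a variable, so is $H\sigma$. Hence $M\sigma$ is ready and neutral, and it belongs to every candidate. If $H$ is an abstraction, then $(HN_1)\sigma$ is ready by the argument above. Apply the induction hypothesis to the head reduct of $M$, and expand.

This proves soundness. Finally, let $FN$ be ready with $\operatorname{lev}F\in C$, in a context renamed into $\Delta$. The identity substitution with arbitrary values is valid. Soundness of $F$ and $N$, together with (I2), shows that $FN$ is good. ∎

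Section 5 constructs an interpretation of every component. Granting this, we can finish.

*Proof of Proposition 1.* Process the components of $G$ in topological order. Lemma 4 shows that all sorts are settled.

Apply Lemma 4 once more with $C=\varnothing$, $L=S$, and all types interpreted by $\mathsf G$. It shows that goodness is preserved by substitutions that send good variables to good terms.

We now prove by induction on typing derivations that every term is good. A variable is good because its declared type is. Sorts, products and abstractions are covered by Lemma 3(1). Weakening and conversion change nothing.

For an application $FN$, both $F$ and $N$ are good by induction. So $\operatorname{ty}F=\Pi x{:}A.B$ is good, hence $B$ is good, and hence so is $B[N/x]$. The application is ready, and therefore good. ∎

## 5. Constructing the interpretations

### 5.1 Components that fail (O1)

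Let every $\operatorname{Val}(T)$ be the set of functions $C\to\mathrm{Cand}$. Interpret a normal neutral type with head $y$ and sort $c\in C$ by $\rho(y)(c)$. Conditions (I1) and (I2) define the remaining cases.

To check (I3), view $B$ as a tree whose inner nodes are products with sort in $C$. Call a leaf *critical* if it is neutral with head $x$ and has its sort in $C$. Its path to the root is a walk in $C$.

Critical leaves of the same sort have paths of the same parity. If $C$ has no odd closed walk, this follows by closing two such paths with the same return walk. If no rule lies entirely in $C$, then at most one leaf has its sort in $C$.

Let $d(c)$ be the least candidate if the critical leaves of sort $c$ have even paths, and $\mathsf G$ otherwise. The normal form of $B[N/x]$ is obtained by substituting and normalizing at the leaves. Non-critical leaves keep their interpretations. The set in (I2) is antitone in $[\![A]\!]$ and monotone in $[\![B]\!]$, so (I3) follows by induction on the tree.

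### 5.2 Values for the remaining components

Now suppose $C$ satisfies (O1), and put $K=K(C)$. For $i\in\{0,1\}$, let $Q_i$ be the set of sorts having a walk of parity $i$ in $G_C$ to a quantifier sort. Put $Q=Q_0\cup Q_1$. Then $Q\subseteq L\cup C$, and the definitions give:

- **(Q1)** If $(a,b,c)$ is a rule with $b\in K$ and $c\in Q_i$, then $b\in Q_i$, and either $a\in Q_{1-i}$ or $a\notin K$.
- **(Q2)** If $(a,b,c)$ is a rule with $b,c\in C$, then $a\in Q_0$ or $a\notin K$.

A sort is *even* if it is in $Q_0\setminus Q_1$, *odd* if it is in $Q_1\setminus Q_0$, and *mixed* if it is in both. We use the same words for types of these sorts and for their values.

A $\Delta$-type is *proper* if its sort is in $Q$ and it has a normal form. For every other type put $\operatorname{Val}(T)=\{\bullet\}$. The dummy value $\bullet$ counts as neither even, odd nor mixed.

Let $T$ have its sort in $Q$, or be convertible to a sort in $C$. A *spine* of $T=T_0$ is a sequence $N_1,\dots,N_k$ of $\Delta$-terms, taken up to conversion, such that
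$$T_{j-1}=_\beta\Pi x_j{:}A_j.B_j,\qquad N_j:A_j,\qquad T_j=B_j[N_j/x_j],$$
and $T_k$ is convertible to a sort in $C$. We call the $A_j$ *argument types* of $T$. A *stack* is a spine together with values $d_j\in\operatorname{Val}(A_j)$, written $(N_1,d_1)\cdots(N_k,d_k)$. The empty stack is $\langle\rangle$.

Reading a nonempty spine backwards shows that every $T_j$ has its sort in $K$. By (Q1), if $T$ has its sort in $Q_i$, then its proper argument types have their sorts in $Q_{1-i}$. In particular, proper argument types of mixed types are mixed.

The next lemma is the only place where the absence of an obstruction is used.

**Lemma 5.** *On proper mixed types, the relation "is an argument type of" is well founded.*

*Proof.* If $T'$ is a proper argument type of $T$, then $G_C$ has a walk from the sort of $T'$ to that of $T$ which begins with a negative edge. Along an infinite descending chain, the sorts would eventually stay in one component $D$ of $G_C$. This component contains a negative edge and satisfies (O3). Since $(C,D)$ is not an obstruction,
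$$\text{every rule }(a,b,c)\text{ with }b,c\in D\text{ has }a\notin K(D).\tag{1}$$

For normal types, put $w(\Pi x{:}A.B)=1+w(A)+w(B)$ if the product has its sort in $D$, and $w=0$ in all other cases. Let $\theta$ substitute only for variables with levels outside $K(D)$. By (H), a neutral type with sort in $D$ stays neutral under $\theta$. Consequently, for a normal type $R$:

- if $R$ has its sort in $D$ and $R\theta$ is convertible to a product, then $R$ is a product;
- if $R\theta$ has a normal form, then $w(\operatorname{nf}(R\theta))=w(R)$, by induction on $R$.

Let $T'$ be the $j$-th argument type of a spine of $T$, both proper and with sorts in $D$. The sorts of $T_0,\dots,T_{j-1}$ lie on a walk between these two sorts, so they are in $D$. By (1), the levels of $x_1,\dots,x_{j-1}$ are outside $K(D)$.

By the first observation, $\operatorname{nf}T$ begins with $j$ products, and $T'=_\beta A\theta$, where $A$ is its $j$-th domain and $\theta$ substitutes for $x_1,\dots,x_{j-1}$. By the second,
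$$w(\operatorname{nf}T')=w(A)<w(\operatorname{nf}T).$$
So there is no infinite descending chain. ∎

For proper mixed $T$, define $\operatorname{Val}(T)$ by well-founded recursion as the set of all functions from stacks of $T$ to $\mathrm{Cand}$.

Even and odd types refer to each other, and we construct their values in stages. For proper types of the indicated parity, let:

- $\mathrm{Odd}_0(T)=\varnothing$;
- $\mathrm{Even}_n(T)$ be the set of all $\mathrm{Cand}$-valued functions on stacks of $T$ formed with odd values from $\mathrm{Odd}_n$;
- $\mathrm{Odd}_{n+1}(T)$ be the set of all $\mathrm{Cand}$-valued functions on stacks of $T$ formed with even values from $\mathrm{Even}_n$.

Injections $\mathrm{Odd}_n\to\mathrm{Odd}_{n+1}$ induce surjective restriction maps $\mathrm{Even}_{n+1}\to\mathrm{Even}_n$. These in turn induce injections $\mathrm{Odd}_{n+1}\to\mathrm{Odd}_{n+2}$. Start from the empty maps.

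For odd $T$, put $\operatorname{Val}(T)=\bigcup_n\mathrm{Odd}_n(T)$. For even $T$, let $\operatorname{Val}(T)$ consist of all $\mathrm{Cand}$-valued functions on stacks of $T$. Restriction maps even values onto each $\mathrm{Even}_n$. We may therefore regard odd values as functions on stacks too, compatibly with the injections.

An odd value has *depth at most $n$* if it lies in $\mathrm{Odd}_n$. For even values, write $u\sim_n u'$ if they agree on all stacks whose odd values have depth at most $n$. By construction:

> **(D)** A function on the stacks of a proper odd type is a value of depth at most $n+1$ if and only if it is unchanged when even values in the stack are replaced by $\sim_n$-related ones.

All the sets $\operatorname{Val}(T)$ are nonempty.

### 5.3 Evaluation

A term is *active* if its level is in $Q$, or if it is a type with sort in $C$. An active application has its level in $K$. An active application $FN$ is *frozen* if $\operatorname{lev}F\notin Q$.

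We define a candidate $E(M,\eta,\pi)$ for every active $M$, every environment $\eta$, and every stack $\pi$ of the type of $M\sigma$. The term need not be normal or good, and the environment need not be valid. We use two abbreviations:

- $[\![T]\!]\eta=E(T,\eta,\langle\rangle)$ if $T$ is a type with sort in $C$, and $[\![T]\!]\eta=\mathsf G$ otherwise.
- $v(N,\eta)$ is the function $E(N,\eta,\cdot)$ if the type of $N\sigma$ is proper, and $\bullet$ otherwise.

The definition is by structural recursion:

1. $E(x,\eta,\pi)=\rho(x)(\pi)$, or $\mathsf G$ if $\rho(x)=\bullet$.
2. $E(s,\eta,\langle\rangle)=\mathsf G$.
3. $E(\Pi x{:}A.B,\eta,\langle\rangle)$ is the set described in (I2).
4. $E(\lambda x{:}A.M,\eta,(N,d)\pi)=E(M,\eta[x\mapsto(N,d)],\pi)$ if the conversion class $N$ meets $[\![A]\!]\eta$. Otherwise it is $\mathsf G$.
5. $E(FN,\eta,\pi)=E(F,\eta,(N\sigma,v(N,\eta))\pi)$ if $FN$ is not frozen. Otherwise it is $\mathsf G$.

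In clause 4 the body is active by (Q1). Each clause depends on $\sigma$ only up to conversion. Clause 5 requires $v(N,\eta)$ to be a value, which needs proof when the level of $N$ is odd.

Call $(\eta,\pi)$ and $(\eta',\pi')$ *$(n,m)$-close* if they differ only in even values, corresponding even values are $\sim_m$-related, and all their odd values have depth at most $n$.

**Lemma 6.** *Evaluation is well defined. For each active $M$ and each $n$, there is $m=m(M,n)$ such that $E(M,\cdot,\cdot)$ agrees on $(n,m)$-close pairs.*

*Proof.* We prove both statements together by induction on $M$. Increasing $m$ preserves the second statement.

Suppose the lemma holds for a term $N$ of odd level, the type of $N\sigma$ is proper, and the odd values of $\eta$ have depth at most $n$. Stacks of an odd type contain no odd values. By (D), $v(N,\eta)$ is therefore a value, of depth at most $m(N,n)+1$. Environments are finite, so such an $n$ always exists. This justifies clause 5. It remains to find the bounds.

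For a variable take $m=n$. If its level is even, the two stacks coincide and the definition of $\sim_n$ applies. If its level is odd, use (D). If it is mixed, both the values and the stacks coincide. Dummy values, sorts and frozen applications give constant results.

For an abstraction, take the maximum of the bounds for the subterms that are evaluated. Moving an entry from the stack to the environment preserves closeness.

The same maximum works for a product. Its codomain is evaluated only when its sort is in $C$, and then the new variable is not odd, by (Q2). Extending both environments by the same $(N,d)$ thus preserves closeness.

For an application $FN$ that is not frozen, choose $m$ as follows.

- If $N$ has odd level, put $k=m(N,n)$. For $m\ge k$ its two values are equal, and have depth at most $k+1$ unless they are $\bullet$. Take $m=\max(k,\,m(F,\max(n,k+1)))$.
- If $N$ has even level, put $k=m(F,n)$. For $m\ge m(N,\max(n,k))$ its two values are $\sim_k$-related or both $\bullet$. Take such an $m\ge k$.
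- If $N$ has mixed level, take $m=\max(m(N,n),m(F,n))$.
- Otherwise its value is $\bullet$, and $m=m(F,n)$ works. ∎

Conditions (I1) and (I2) hold by definition. We now prove (I3).

### 5.4 Substitution and reduction

Call a variable *substitutable* if its level is in $Q$ or outside $K$.

**Lemma 7.** *Let $x:A$ be substitutable, let $N:A$, and suppose $A\sigma$ has a normal form. For active $M$,*
$$E(M[N/x],\eta,\pi)=E(M,\eta[x\mapsto(N\sigma,v(N,\eta))],\pi).$$

*Proof.* Induct on $M$, allowing further declarations after $x$. If $M=x$, then $x$ is active, so its level is in $K$ and hence in $Q$. Thus $A\sigma$ is proper, and both sides equal $v(N,\eta)(\pi)$.

In every other case the same clause applies on both sides, because substitution preserves sorts and levels. The instantiated terms and types in that clause are the same on both sides, and the recursive calls agree by induction. ∎

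Inductively, an active term is *clean* if either:

- it is a neutral frozen application; or
- it is not a frozen application, and all its active immediate subterms are clean.

Active normal terms are clean.

The head of a neutral frozen application $FN$ has its level in $K\setminus Q$. Indeed, a positive walk in $G_C$ leads to that level from $\operatorname{lev}F\in K\setminus Q$. The head is therefore not substitutable. It follows by induction that cleanliness is preserved by substituting a clean or inactive term for a substitutable variable.

Cleanliness is also preserved by reduction. A clean redex $(\lambda x{:}A.M)N$ is not frozen, so the abstraction has its level in $Q$. By (Q1), $M$ is active, hence clean, and $x$ is substitutable. So the contractum is clean. Steps below the root are handled by induction.

**Lemma 8.** *Suppose all good terms of rank less than $n$ are sound. Let $M$ be clean and good, of rank less than $n$. If $\eta$ is valid and $M\to_\beta M'$, then $E(M,\eta,\pi)=E(M',\eta,\pi)$ for all $\pi$.*

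*Proof.* Induct on the rank of $M$. By iterating the induction hypothesis,
$$[\![A]\!]\eta=[\![\operatorname{nf}A]\!]\eta\tag{2}$$
for every good type $A$ of smaller rank that is clean or inactive.

If $M$ is frozen, it is neutral, and both sides are $\mathsf G$.

Suppose the step contracts $M=(\lambda x{:}A.M_0)N$. Soundness of $N$ and (2) give $N\sigma\in[\![A]\!]\eta$. So the test in clause 4 succeeds. Moreover $N\sigma$ is good, so its type $A\sigma$ has a normal form. Clauses 5 and 4, followed by Lemma 7, give
$$E(M,\eta,\pi)=E(M_0,\eta[x\mapsto(N\sigma,v(N,\eta))],\pi)=E(M',\eta,\pi).$$

Otherwise the step lies inside an immediate subterm. An inactive subterm affects evaluation only through its conversion class. An active subterm is covered by the induction hypothesis, provided the environments in the recursive calls are valid.

These environments change only under a binder $x{:}A$, in clauses 3 and 4. There $x$ is sent to a term that belongs, or can be chosen in its conversion class to belong, to $[\![A]\!]\eta=[\![\operatorname{nf}A]\!]\eta$. Also, $\operatorname{lev}x$ is a predecessor of a sort in $C\cup Q$, so it lies in $L\cup C$. The extended environment is therefore valid. ∎

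Now take the data of (I3), and put $N_0=\operatorname{nf}N$ and $d=v(N_0,\eta)$. By (Q2), $x$ is substitutable, so $B[N_0/x]$ is clean. It is a reduct of $B[N/x]$, so it is good of rank less than $n$. Soundness of $N$ shows that $A\sigma$ has a normal form. Lemmas 7 and 8 give
$$[\![B]\!]\eta[x\mapsto(N\sigma,d)]=[\![B[N_0/x]]\!]\eta=[\![\operatorname{nf}(B[N/x])]\!]\eta .$$
This proves (I3) and completes the proof of Proposition 1.

## 6. An obstruction yields a paradox

We prove Proposition 2. Fix an obstruction $(C,D)$, add the constants $O_s,\bot_s$, and declare variables $o_s:O_s$. The standard metatheory covers such constants [2].

A positive edge from a rule $(a,b,c)$ turns a type $T:b$ into $O_a\to T:c$. Iterating along a positive walk gives a *padding* $\vec O\to T$. We pass between $T$ and its padding by $M\mapsto\lambda\_.M$ and $M\mapsto M\vec o$, where $\lambda\_$ denotes the appropriate string of vacuous abstractions. Note that $(\lambda\_.M)\vec o=_\beta M$.

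### 6.1 Classical logic in $C$

A *proposition* is a type with sort in $C$. For a negative edge $e$ within $C$, coming from $(a,b,c)$, write $\bot_e=\bot_b$. Walks in $C$ act on propositions: a positive edge pads, and a negative edge $e$ sends $A$ to $A\to\bot_e$.

Let $e,e'$ be negative edges within $C$ such that a positive walk leads from the target of $e$ to the source of $e'$. For each such pair declare
$$f_{e,e'}:(\vec O\to\bot_e)\to\bot_{e'}.$$
The padding follows the positive edge of the rule of $e$, and then the chosen walk. Let $\Gamma_0$ consist of the $o_s$ and the $f_{e,e'}$.

Since $C$ is strongly connected, these variables turn an inhabitant of any $\bot_e$ into an inhabitant of any other. Call an extension of $\Gamma_0$ *absurd* if these types are inhabited in it.

**Lemma 9.** *No normal term has type $\bot_e$ in $\Gamma_0$.*

*Proof.* Allow additional variables of the types $O_s$, and take a smallest normal term whose type is a possibly empty padding of some $\bot_e$. It is not an abstraction, since its body would be a smaller example. Its type also excludes sorts, constants, products, variables of type $O_s$, and unapplied variables $f_{e,e'}$. So it is $f_{e,e'}N$, and $N$ is a smaller example. ∎

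It remains to show that $\Gamma_0$ is absurd.

Write $\neg A$ for the result of applying a walk in $C$ with exactly one negative edge to $A$. For every choice of walk:

- if $A$ and $\neg A$ are inhabited in $\Gamma$, then $\Gamma$ is absurd;
- if $\Gamma,A$ is absurd, then $\neg A$ is inhabited in $\Gamma$.

These are the rules of minimal negation. They imply that different versions of $\neg A$ are interderivable, and that $\neg\neg\neg A$ and $\neg A$ are interderivable.

Write $\Gamma\Vdash A$ if $\Gamma,\neg A$ is absurd. This holds whenever $A$ is inhabited. Substitution gives a cut rule: if $\Gamma\Vdash A$ and $\Gamma,A$ is absurd, then $\Gamma$ is absurd.

By (O1), any two sorts of $C$ are joined by a walk with a nonzero even number of negative edges. Fix such walks, and let $A^c$ be the result of transporting $A$ to the sort $c$. Then $A^c$ is interderivable with $\neg\neg A$. So it is inhabited in $\Gamma$ exactly when $\Gamma\Vdash A$. Define:

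- $A\Rightarrow B$ as $A^a\to B^b$, using a rule $(a,b,c)$ that lies in $C$;
- $\forall x{:}T.A$ as $\Pi x{:}T.A^b$, when $T$ has a quantifier sort $a$, using a rule $(a,b,c)$ with $b,c\in C$.

The relation $\Vdash$ obeys classical natural deduction for $\neg,\Rightarrow,\forall$. For the introduction rules of $\Rightarrow$ and $\forall$, obtain an inhabitant of the transported conclusion and abstract. For the elimination rules, assume an inhabitant of the product, apply it, and discharge the assumption by cut. The negation rules follow from the two rules above and cut. Proof by contradiction is the definition of $\Vdash$.

Define the other connectives and $\exists$ classically. From now on we reason in this logic, in which $A^c\Leftrightarrow A$ holds. All the constructions commute with substitution.

### 6.2 Power types

Call $Y$ a *power* of $Z$ if it has a membership proposition $z\in y$, for $z:Z$ and $y:Y$, and comprehension terms $\{z\mid A\}:Y$, both commuting with substitution, such that
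$$N\in\{z\mid A\}\ \Leftrightarrow\ A[N/z]$$
for every proposition $A$ and every term $N:Z$. We do not require extensionality.

Each $b\in K(C)$ contains a padding $H_b=\vec O\to t$ of a sort $t\in C$. Let walks in $G_C$ act on types as follows: a positive edge pads, and a negative edge from $(a,b,c)$ sends $Z$ to $Z\to H_b$.

**Lemma 10.** *An odd walk in $G_C$ sends $Z$ to a power of $Z$.*

*Proof.* With one negative edge, the resulting type is $\vec O\to(\vec O\to Z)\to\vec O\to t$, with three possibly different paddings. Put
$$z\in y:=y\,\vec o\,(\lambda\_.z)\,\vec o,\qquad
\{z\mid A\}:=\lambda\_.\lambda z'.\lambda\_.(A[z'\vec o/z])^t .$$

For longer walks it suffices to show that, if $Y_1,Y_2,Y_3$ are successive powers starting from $Z$, then $Y_3$ is a power of $Z$. Put
$$z\in y:=\{p\mid z\in p\}_2\in y,\qquad
\{z\mid A\}:=\{k\mid\{z\mid A\}_1\in k\}_3 .$$
Three uses of comprehension prove the required equivalence. ∎

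Let $Z$ have its sort in $D$, and let $Y$ be a power of $Z$. The rules may not allow quantification over $Y$. However, (O3) and Lemma 10 provide a power $Z^*$ of $Z$ that has a quantifier sort.

For $h:Z^*$ put $r(h)=\{z\mid z\in h\}_Y$, and call the terms $r(h)$ the *elements* of $Y$. Define quantification over $Y$ by
$$\forall y.A:=\forall h{:}Z^*.A[r(h)/y].$$
This obeys the usual rules, with elements as instances and with $r(h)$, for fresh $h$, as eigenvariables. From now on use $r(\{z\mid A\}_{Z^*})$ as the comprehension term of $Y$. It is an element, and it still satisfies comprehension for every $N:Z$.

A *tower* $Z_0,Z_1,\dots$ is obtained by following an infinite walk in $D$, cut into segments with one negative edge each. By (O2), such walks exist. We now have classical higher-order logic, with full comprehension, over $Z_1,Z_2,\dots$.

In particular, we have Leibniz equality, which permits replacement in every proposition. The singleton map $Z_j\to Z_{j+1}$ is provably injective. So is the pairing
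$$\langle y,z\rangle=\{\{y\},\{y,z\}\}:Z_{j+2}.$$
Indeed, $y$ is the only element belonging to all members of the pair, and $y,z$ are the only elements belonging to some member. This argument does not use extensionality.

### 6.3 The contradiction

We derive the paradox of well-founded sets, in the tradition of [9, 11].

Take the rule $(a,b,c)$ in (O2). Since $a\in K(D)$, some typable sort $t\in D$ has a padding $\vec O\to t$ of sort $a$. For a variable $X:t$, choose a tower $Z_j(X)$ with $Z_0(X)=X$ such that $Z_n(X)$ has sort $b$ for some $n\ge7$. Form
$$U=\Pi\xi{:}(\vec O\to t).\,Z_n(\xi\vec o)\ :\ c .$$
Write $u\cdot X=u(\lambda\_.X)$ and $\Lambda X.M=\lambda\xi.M[\xi\vec o/X]$. Then $(\Lambda X.M)\cdot X'=_\beta M[X'/X]$.

Next choose a tower starting at $W_0=U$ in which $W_m$ has sort $t$ for some $m\ge1$. Put $X_0=W_m$, and continue the tower by $W_{m+j}=Z_j(X_0)$. Let $V=Z_1(X_0)$. The $m$-fold singleton map $\iota:W_1\to V$ is injective.

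An element $R$ of $Z_4(X)$ represents a binary relation on $Z_1(X)$. Write $R_y=\{z\mid\langle z,y\rangle\in R\}$. For an element $p$ of $Z_2(X)$, let $\operatorname{code}(R,p):Z_{n-1}(X)$ be obtained from $\langle R,\{\{p\}\}\rangle:Z_6(X)$ by iterated singletons. This coding is injective. Define
$$i_X(R,p)=\iota\,\{u\mid\operatorname{code}(R,p)\in u\cdot X\}\ :\ V .$$

For $\alpha:Z_{n-1}(X)$ and $v,w:V$, put
$$\psi(X,\alpha,v):=\exists R,p,y.\ \alpha=\operatorname{code}(R,p)\ \wedge\ y\in p\ \wedge\ v=i_X(R,R_y),$$
$$v\prec w:=\exists g.\ w=\iota g\ \wedge\ \big(\Lambda X.\{\alpha\mid\psi(X,\alpha,v)\}\big)\in g ,$$
where $g$ ranges over $W_1$.

Write $i=i_{X_0}$. Injectivity of $\iota$ and two uses of comprehension show that $v\prec i(R,p)$ is equivalent to $\psi(X_0,\operatorname{code}(R,p),v)$. Injectivity of the coding then gives
$$v\prec i(R,p)\ \Leftrightarrow\ \exists y.\ y\in p\wedge v=i(R,R_y).\tag{3}$$

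Now fix $R=\{q\mid\exists z,y.\ q=\langle z,y\rangle\wedge z\prec y\}$, so that $z\in R_y\Leftrightarrow z\prec y$. Put $\delta y=i(R,R_y)$. By (3),
$$v\prec\delta y\ \Leftrightarrow\ \exists z.\ z\prec y\wedge v=\delta z.\tag{4}$$

Define accessibility by
$$\operatorname{Acc}(x):=\forall p.\ \big(\forall y.(\forall z.\,z\prec y\Rightarrow z\in p)\Rightarrow y\in p\big)\Rightarrow x\in p .$$
Comprehension gives $\prec$-induction over accessible elements. Also, an element whose predecessors are all accessible is accessible. Induction and (4) now prove two facts about every accessible $y$.

1. $\delta y$ is accessible, because its predecessors are the $\delta z$ with $z\prec y$.
2. $\delta y\not\prec y$. Otherwise (4) gives $\delta\delta y\prec\delta y$, contradicting the induction hypothesis for the predecessor $\delta y$.

Let $\omega=i(R,\{y\mid\operatorname{Acc}(y)\})$. By (3), its predecessors are exactly the $\delta y$ with $y$ accessible. By the first fact, $\omega$ is accessible. Hence $\delta\omega\prec\omega$, contradicting the second fact.

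Thus some term has type $\bot_e$ in $\Gamma_0$. By subject reduction and Lemma 9, it has no normal form. This proves Proposition 2 and completes the proof of Theorem A. ∎

## 7. The λΠ-calculus modulo

The calculus $\lambda\Pi_P$ of [5] extends λΠ with constants
$$U_s:\mathit{Type},\qquad \varepsilon_s:U_s\to\mathit{Type},\qquad \dot s:U_{s'},\qquad
\dot\Pi_r:\Pi X{:}U_a.(\varepsilon_aX\to U_b)\to U_c,$$
for sorts $s$, axioms $s:s'$ and rules $r=(a,b,c)$. Its rewrite rules are
$$\varepsilon_{s'}\,\dot s\longrightarrow U_s,\qquad
\varepsilon_c(\dot\Pi_rXY)\longrightarrow\Pi x{:}\varepsilon_aX.\ \varepsilon_b(Yx).$$
It is confluent and satisfies subject reduction [1, 5]. Its terms divide into objects, type families and kinds. Kinds have the form $\Pi\vec x{:}\vec A.\mathit{Type}$, and only object variables can be bound.

*Proof of Theorem B.* **Suppose $P$ has no obstruction.** Add two new sorts $\tau,\kappa$, and put $S'=S\cup\{\tau\}$. Let $P^\sharp$ extend $P$ by:

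- axioms $s:\tau$ for each $s\in S$ that has no axiom, and $\tau:\kappa$;
- rules $(a,b,\tau)$ for each pair $a,b\in S'$ that has no rule in $P$;
- rules $(a,\kappa,\kappa)$ for $a\in S'$.

This system is functional. Its restriction to $S'$ is Assaf's minimal completion [1].

It has no obstruction. Every new edge ends in $\tau$ or $\kappa$, and the only new components are $\{\tau\}$ and $\{\kappa\}$. The component $\{\kappa\}$ contains no negative edge. The component $\{\tau\}$ has no quantifier sort, because $K(\{\tau\})=\{\kappa\}$ and no rule begins with $\kappa$. For an old component, all quantifier sorts and all walks to them belong to $P$. Moreover, $K(X)\cap S$ is unchanged for $X\subseteq S$. So an obstruction of $P^\sharp$ would be one of $P$. By Theorem A, $P^\sharp$ is strongly normalizing.

Adapting the back translations of [1, 5], define
$$U_s^\circ=\dot s^\circ=s,\qquad(\varepsilon_sM)^\circ=M^\circ,\qquad
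\dot\Pi_r^\circ=\lambda X{:}a.\lambda Y{:}(X\to b).\Pi x{:}X.Yx .$$
An unapplied $\varepsilon_s$ becomes $\lambda X{:}s.X$, and the remaining clauses are homomorphic. For a kind $J$, let $J^\circ_s$ be its translation with the final $\mathit{Type}$ replaced by $s$. In contexts, a variable of kind $J$ receives the type $J^\circ_\tau$.

The translation commutes with substitution of objects. A β-step or a $\dot\Pi$-step becomes one or more β-steps. A step $\varepsilon_{s'}\dot s\to U_s$ leaves the translation unchanged. In particular, conversion is preserved.

Induction on derivations shows that translated contexts are well formed and that:

1. if $J$ is a kind, then $J^\circ_s$ is a type for every $s\in S'$;
2. if a family $F$ has kind $J$, then $F^\circ:J^\circ_s$ for some $s\in S'$;
3. if an object $M$ has type $A$, then $M^\circ:A^\circ$.

The cases of constants, products and abstractions hold because every sort in $S'$ is typable, those in $S$ have their types in $S'$, and all required products exist in $P^\sharp$. Application uses commutation with substitution. Conversion between kinds keeps the same $s$.

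An infinite reduction in $\lambda\Pi_P$ cannot eventually consist only of steps $\varepsilon_{s'}\dot s\to U_s$, since these decrease size. It would therefore give an infinite reduction in $P^\sharp$. Hence $\lambda\Pi_P$ is strongly normalizing.

**Suppose $P$ has an obstruction.** Take the term $M$ given by Proposition 2 for a finite subsystem that witnesses it. Apply the translation $|\cdot|$ of [5], treating $O_s$ and $\bot_s$ as variables of type $U_s$. The soundness proof in [5] applies with these constants handled as variables. So $|M|$ is typable in $\lambda\Pi_P$, and induction on $M$ gives $|M|^\circ=_\beta M$.

If $N$ is a typable normal term of $\lambda\Pi_P$, then $N^\circ$ has a β-normal form. This follows by induction on $N$. The only new redexes come from $\dot\Pi_r$, which takes at most two arguments. With one argument, a single contraction suffices. With two, $(\dot\Pi_rAY)^\circ$ reduces to $\Pi x{:}A^\circ.Y^\circ x$, and a normal term applied to a variable normalizes.

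Thus a normal form of $|M|$ would give, by confluence, a normal form of $M$. So $\lambda\Pi_P$ is not weakly normalizing.

**The counterexample.** Take the sorts $*,\Box,t$, the axiom $*:\Box$, and the rules $(*,*,*)$ and $(t,\Box,*)$. The sort $t$ is not live. The live part is the simply typed λ-calculus, so $P$ is strongly normalizing. In the full specification, the positive edge $\Box\to *$ puts $*$ in $K(\{*\})$. Then $C=D=\{*\}$ is an obstruction, so $\lambda\Pi_P$ is not weakly normalizing. ∎
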